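# Equiangular Frames, the Fekete Problem, and Phase Transitions in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that doubled equiangular tight frames, whenever they exist, are exactly the minimizers of the logarithmic energy of $N$ points on $S^{n-1}$, provided that $2n<N\le 2(1+\epsilon)n$. Here $\epsilon>0$ is an absolute constant. As a consequence, the logarithmic energy can have $N^{(1/4-o(1))N}$ non-congruent global minimizers, and the Coulomb energy can have as many local minimizers. We also obtain an infinite family of phase transitions for the Riesz energy with $N>2n$.

## 1 Introduction

### 1.1 History and Context

Let $X$ be a set of $N$ points on the unit sphere $S^{n-1}\subset\mathbb R^n$. For $s>-2$ define
$$E_s(X)=\sum_{x\ne y}f_s(x\cdot y),\qquad f_s(t)=\frac{(1-t)^{-s/2}-1}{s/2},\qquad f_0(t)=-\log(1-t).$$
The sum runs over ordered pairs. Up to normalization, $E_s$ is the Riesz energy, and $s=1$ gives Thomson's problem. Minimizing $E_0$ is the *Fekete problem*, which asks for the largest product of mutual distances. On $S^2$ it is the subject of Smale's seventh problem [Sm].

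Exact solutions are scarce. Here are the results closest to ours.

- The linear programming method [Y], [KY], [CK] handles simplices, cross polytopes, the other sharp configurations, and the 600-cell. Three-point bounds handle 288 points in $\mathbb R^{16}$ [CLL]. All of these minimize every $E_s$.
- The Fekete problem is solved for five points on $S^2$ in [DLT], and for $N=n+2$ in [DM].
- Schwartz [S] proves the Melnyk–Knop–Smith conjecture [MKS]. For five points on $S^2$, the triangular bi-pyramid is the minimizer up to $s\approx15.048$, where a square pyramid takes over.
- Further small cases on $S^2$ have recently been settled with computer assistance. See [Sh] for $N=7$ and [KLT] for $N=8$.

For $N>2n$, the only infinite family in this list with growing dimension consists of the sharp configurations of [CGS], which have $N\approx n^{4/3}$. Just above $2n$ there is a conjecture of [BBCGKS]: for $n\geq6$, the *diplo-simplex* (a regular simplex together with its negative) minimizes the harmonic energy of $2n+2$ points. Balla [B] gives asymptotic results for spherical codes in this range.

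A second theme is the number of minima. Experiments going back to Erber and Hockney [EH] suggest that Thomson's problem has exponentially many local minima. We know of no proof of such growth, on $S^2$ or on spheres of growing dimension.

### 1.2 The Main Results

Throughout the paper,
$$L>n,\qquad N=2L,\qquad \alpha=\frac Nn,\qquad a^2=\frac{L-n}{n(L-1)},\qquad a>0.$$
An *equiangular tight frame* (ETF) is a list of unit vectors $u_1,\dots,u_L\in\mathbb R^n$ with $|u_i\cdot u_j|=a$ for $i\neq j$. This is the equality case of Welch's bound [We], and it forces $\sum u_iu_i^T=(L/n)I$. We call $\{\pm u_1,\dots,\pm u_L\}$ a *doubled frame*. The diplo-simplex is the case $L=n+1$.

**Theorem 1.1 (Fekete).** *There is an absolute constant $\epsilon>0$ with the following property. If $n<L\le(1+\epsilon)n$, then any $2L$ points on $S^{n-1}$ satisfy*
$$\prod_{i<j}\|x_i-x_j\|\le 2^{L^2}(1-a^2)^{L(L-1)/2}.$$
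*Equality holds if and only if the points form a doubled frame.*

In particular, the diplo-simplex is the unique solution of the Fekete problem for $2n+2$ points whenever $n\ge1/\epsilon$.

It follows from [CK] that doubled frames are optimal among *antipodal* configurations. The difficulty is to remove that hypothesis. Some restriction on $L/n$ is necessary: when $N/n=5/2$ and $n$ is large, mutually orthogonal regular pentagons violate the inequality (see §2.1).

**Theorem 1.2 (Counting).** *There is an infinite sequence of pairs $(n,N)$, with $N/n$ tending to a limit in $(2,2+2\epsilon)$, along which $E_0$ has at least $N^{(1/4-o(1))N}$ pairwise non-congruent global minimizers. For each fixed $s>-2$, including Thomson's exponent $s=1$, all of them are nondegenerate local minimizers of $E_s$ once $N$ is large.*

Here *nondegenerate* means that the kernel of the Hessian consists of the infinitesimal rotations.

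**Theorem 1.3 (Phase Transition).** *Fix $\epsilon'\in(0,\epsilon)$ and let $n$ be sufficiently large. Suppose that an ETF exists with $(1+\epsilon')n\le L\le(1+\epsilon)n$. Then there is $s_*\in(0,2n^{2/5})$ such that:*

1. *For $s\in[0,s_*)$, the minimizers of $E_s$ are exactly the doubled frames.*
2. *For $s=s_*$, the doubled frames are minimizers, and so is some configuration which is not a doubled frame.*
3. *The doubled frames are nondegenerate local minimizers for all $s\in[0,2n^{2/5}]$, but they are not global minimizers for $s=2n^{2/5}$.*

Theorem 1.2 supplies infinitely many cases to which Theorem 1.3 applies.

These results have limits. We do not prove that $s_*>1$, so for the Coulomb energy we obtain only local minimality. We do not identify the competing configuration at $s_*$. The dimension grows with $N$, so the Erber–Hockney question on $S^2$ remains open. The constant $\epsilon$ is effective, but we have not computed it.

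### 1.3 Verification

The proof has five parts. Parts 1–4 can be checked separately after reading §2 and §3.1.

**Part 0, Assembly (§3).** We deduce Theorem 1.1 from Parts 1 and 2.

**Part 1, Cells (§4).** We split an arbitrary configuration into nearly antipodal pairs and single points. Each piece pays a definite price for failing to look like an isolated antipodal pair. This part contains the only numerical work, which can be checked with a calculator.

**Part 2, Interactions (§5).** We show that the interactions with nearly perfect pairs almost cancel.

**Part 3, Local Analysis (§6).** We estimate the Hessian at a doubled frame.

**Part 4, Counting (§7).** We produce many doubled frames.

In §8 we combine Theorem 1.1 with Part 3 to prove Theorem 1.3.

## 2 Preliminaries

In §§2–5 we assume $n<L\le(1+\epsilon)n$ with $\epsilon\le1/2$. Thus $2<\alpha\le2+2\epsilon\le 3$ and $a^2\le\epsilon$. The points of $X$ are distinct, and all constants implied by $O(\cdot)$ are absolute.

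### 2.1 The Excess Energy

Define
$$\phi(t)=-\log(1-t)-t-\tfrac12t^2,\qquad \Gamma=-\phi(-1)=\log2-\tfrac12=0.193147\ldots$$
Since $\phi'(t)=t^2/(1-t)$, the function $\phi$ is increasing. Also $\phi(t)+\phi(-t)\ge0$.

As in the linear programming method, we subtract a tangent line from the even part of $f_0$. Put
$$c=\frac1{2(1-a^2)},\qquad \psi(t)=f_0(t)-t+\tfrac12\log(1-a^2)-c(t^2-a^2).$$
For $|t|<1$ we have $\psi=R+\omega$, where
$$R(t)=-\tfrac12\log\frac{1-t^2}{1-a^2}-c(t^2-a^2),\qquad \omega(t)=\operatorname{artanh}t-t.$$
Convexity in $t^2$ gives $R\ge0$, with equality only at $t=\pm a$.

We also have $\psi=\phi+\kappa_0-\kappa t^2$, where $\kappa=c-\frac12\le\epsilon$ and $\kappa_0=\kappa+\frac12\log(1-a^2)\in[0,\kappa]$. Hence
$$\psi(t)\ge\phi(t)-\epsilon t^2,\qquad \psi(-1)\le-\Gamma.\tag{1}$$

Let
$$F=\sum_{x\in X}xx^T,\qquad \Delta=\operatorname{tr}(F-\alpha I)^2,\qquad E_*=-N\log2-\tfrac12N(N-2)\log(1-a^2).$$
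A doubled frame has energy $E_*$, and the inequality in Theorem 1.1 says that $E_0(X)\ge E_*$.

Since $(N-2)a^2=\alpha-2$, we have $\sum_{x\ne y}((x\cdot y)^2-a^2)=\Delta+N(1-a^2)$. This gives the identity
$$E_0(X)-E_*=\Big\|\sum_x x\Big\|^2+c\Delta+\sum_x\Big(\sum_{y\ne x}\psi(x\cdot y)-\psi(-1)\Big).\tag{2}$$

**Remark.** For orthogonal regular pentagons spanning $\mathbb R^n$, the first two terms in (2) vanish. As $n\to\infty$, each summand in the last term tends to $\frac14-2\log\frac54+\Gamma<0$. So $\epsilon$ must be less than $1/4$.

### 2.2 Cells

Order the two-element subsets of $X$ by inner product, breaking ties in some fixed way. The *choice* of $x$ is the point $y$ for which $\{x,y\}$ comes first among the subsets containing $x$.

We call $\{x,x'\}$ a *pair* if each point is the choice of the other and $x\cdot x'<-3/4$. A point lying in no pair is a *single*. The pairs and singles are the *cells*, and they partition $X$.

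Put $m(x)=\sum_{z\ne x}(x\cdot z)^2$. For a pair $C=\{x,x'\}$, write
$$x=u+w,\qquad x'=-u+w,\qquad \eta=\|w\|^2,\qquad r=\sum_{z\notin C}\big((u\cdot z)^2+(w\cdot z)^2\big).$$
Then $u\perp w$ and $\|u\|^2=1-\eta$. Also $x\cdot x'=-1+2\eta$, so $\eta<1/8$. Finally,
$$m(x)+m(x')=2(1-2\eta)^2+2r.$$

The *defect* of a cell is
$$d(C)=1+m(x)\quad\text{for a single},\qquad d(C)=\eta+\frac{r^2}{1+r}\quad\text{for a pair}.$$

### 2.3 The Spectral Penalty

Let $G$ be the Gram matrix of $X$. Let $\Lambda$ be obtained by applying the function $\mu\mapsto(\mu-\alpha)_+^2$ to the eigenvalues of $G$. The *penalty* of a cell is
$$p(C)=\sum_{x\in C}\Lambda_{xx}\geq0.$$
The matrices $G$ and $F$ have the same nonzero eigenvalues, so
$$\sum_Cp(C)\le\Delta.\tag{3}$$

Given $\beta\in[0,1)$, we always write
$$\lambda=(1-\beta)^2,\qquad \nu=1-\lambda=2\beta-\beta^2,$$
and likewise with subscripts.

For $\mu\ge0$, expanding $((\mu-\alpha)_+-\beta\mu)^2\geq0$ gives $(\mu-\alpha)_+^2\ge\nu\mu^2-2\alpha\beta\mu$. Therefore
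$$\xi^T\Lambda\xi\ge\nu\|G\xi\|^2-2\alpha\beta\,\xi^TG\xi\qquad\text{for all }\xi\in\mathbb R^N.$$
Taking for $\xi$ the coordinate vector $e_x$, we get
$$\Lambda_{xx}\ge\nu(1+m(x))-2\alpha\beta.\tag{4}$$
Optimizing in $\beta$ gives
$$\Lambda_{xx}\ge\frac{(1+m(x)-\alpha)_+^2}{1+m(x)}.\tag{5}$$

For a pair, we use $\xi=(e_x-e_{x'})/\sqrt2$ with a parameter $\beta_1$, and $\xi=(e_x+e_{x'})/\sqrt2$ with a parameter $\beta_2$. The quantities $(\xi^TG\xi,\ \|G\xi\|^2)$ are respectively
$$\Big(2(1-\eta),\ 4(1-\eta)^2+2\sum_{z\notin C}(u\cdot z)^2\Big),\qquad\Big(2\eta,\ 4\eta^2+2\sum_{z\notin C}(w\cdot z)^2\Big).$$
Adding the two inequalities and using $\alpha=2+O(\epsilon)$, we get
$$\tfrac12p(C)\ge\sum_{z\notin C}\big(\nu_1(u\cdot z)^2+\nu_2(w\cdot z)^2\big)-J(\eta)-O(\epsilon),\tag{6}$$
where
$$J(\eta)=2(1-\eta)(\beta_1^2+\nu_1\eta)+4\beta_2\eta-2\nu_2\eta^2.$$

**Lemma 2.1.** *A single has $d\le6+4p$. A pair has $d\le9\eta+8p+4\epsilon$.*

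**Proof:** For a single with $1+m\ge2\alpha$, (5) gives $p\ge(1+m)/4$. Otherwise $d\le6$.

For a pair with $r<8\eta+4\epsilon$, use $r^2/(1+r)\le r$. Suppose instead that $r\geq8\eta+4\epsilon$. One of the two points has $m\ge1-4\eta+r$, and the right side of (5) increases with $m$. Hence
$$p\ge\frac{(r/2)^2}{2+r}\ge\frac{r^2}{8(1+r)}.\qquad♠$$

## 3 Proof Assembly

### 3.1 Two Estimates

**Theorem 3.1 (Cell).** *There are absolute constants $c_0>0$ and $\theta\in(0,1/4)$ such that, for every cell $C$ and every set $Z$ with $C\subset Z\subset X$,*
$$\sum_{x\in C}\Big(\Gamma+\sum_{z\in Z-\{x\}}\phi(x\cdot z)\Big)+\Big(\frac12-\theta\Big)p(C)\ge c_0\,d(C)-O(\epsilon).$$

Fix $\delta\in(0,1/8)$. A cell is *good* if it is a pair with $\eta\le\delta$ and $r\le\delta$. All other cells are *bad*. Every bad cell has $d\ge\delta^2/2$. Define
$$D=\sum_{\rm bad}d(C),\qquad W=\sum_{\rm good}\eta.$$
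Let $\mathcal I$ be the set of ordered couples $(x,y)$ whose points lie in different cells, at least one of which is good.

**Theorem 3.2 (Interaction).**
$$\Big|\sum_{(x,y)\in\mathcal I}\omega(x\cdot y)\Big|=O(\sqrt\delta)\,(D+W+\Delta).$$

### 3.2 Proof of Theorem 1.1

We split the last term of (2) into three parts.

First consider the terms with both points in bad cells, together with the terms $-\psi(-1)$ belonging to those points. Apply (1), and apply the Cell Theorem with $Z$ the union of the bad cells. Each bad cell satisfies $1+\sum_{x\in C}m(x)=O(d(C)/\delta^2)$. So by (3), this part is at least
$$\big(c_0-O(\epsilon/\delta^2)\big)D-\big(\tfrac12-\theta\big)\Delta.$$

Next, each good pair contributes $2(\psi(-1+2\eta)-\psi(-1))$. This is at least $\eta$, because $\psi'\ge\phi'\ge1/4$ on $[-1,-3/4]$.

The remaining terms are indexed by $\mathcal I$. For these we write $\psi=R+\omega$ and use the Interaction Theorem.

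Since $c\ge1/2$, we obtain
$$E_0(X)-E_*\ge\big(c_0-O(\epsilon/\delta^2)\big)D+W+\theta\Delta+\sum_{\mathcal I}R(x\cdot y)-O(\sqrt\delta)(D+W+\Delta).$$
We choose first $\delta$ and then $\epsilon$ small enough that
$$E_0(X)-E_*\ge\tfrac12(c_0D+W+\theta\Delta)+\sum_{\mathcal I}R(x\cdot y)\ge0.$$

Suppose equality holds. Then $D=0$, so every cell is a good pair. Since $W=0$, every pair is antipodal. Since the terms $R(x\cdot y)$ vanish, all other inner products are $\pm a$. Hence $X$ is a doubled frame. Conversely, a doubled frame has energy $E_*$. ♠

## 4 The Cell Theorem

### 4.1 Singles

Define $J_0(\gamma)=2-2\sqrt{1-2\gamma}-\gamma$. Equation (4), with $\nu=2\gamma$, says that a single has
$$\tfrac12p\ge\gamma\,m(x)-J_0(\gamma)-O(\epsilon).\tag{7}$$

**Lemma 4.1 (A1).** *For each single $x$ there is $\gamma\in[0.16,0.2]$ such that, for all $Z\subset X$,*
$$\Gamma+\sum_{z\in Z-\{x\}}\phi(x\cdot z)\ge-\gamma\,m(x)+J_0(\gamma)+10^{-4}.$$

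**Proof:** For $\rho\in(0,1]$, let
$$\gamma(\rho)=-\frac{\phi(-\rho)}{\rho^2}=\int_0^1\frac{\rho v^2}{1+\rho v}\,dv.$$
This function is increasing and concave, and
$$0.16<\gamma(3/4)<0.16154,\qquad \gamma'(3/4)<0.141,\qquad \gamma(1)=\Gamma.$$
Also $J_0(0.16154)<0.19296$, and $0<J_0'<1.56$ on $[0,\Gamma]$.

Let $y$ be the choice of $x$. Put $\rho=\max(3/4,-x\cdot y)=3/4+h$ and $\gamma=\gamma(\rho)$. The bounds above give
$$J_0(\gamma)\le0.19296+0.22h.$$
Every negative inner product $t$ at $x$ satisfies $\phi(t)\ge-\gamma t^2$, and every nonnegative one satisfies $\phi(t)\ge0$. If $h=0$, we are done, because $\Gamma>0.19314$.

Suppose $h>0$. Since $x$ is a single, the choice of $y$ is a point $x^*\ne x$, and $x^*\cdot y\le-\rho$. Both $x$ and $x^*$ lie within angle $\arccos\rho$ of $-y$. Hence
$$x\cdot x^*\ge2\rho^2-1\ge\tfrac18+3h.$$
This inner product is positive, so the sum in the lemma is at least $-\gamma m(x)+\gamma(1/8+3h)^2$. Finally,
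$$\gamma(1/8+3h)^2\ge0.0025+0.12h+1.44h^2\ge0.22h.\qquad♠$$

### 4.2 Pairs

Let $C=\{x,x'\}$ be a pair and let $z\notin C$. Put $q=(u\cdot z)^2$ and $y=-w\cdot z$. The key identity is
$$(1-x\cdot z)(1-x'\cdot z)=(1+y)^2-q.$$
It gives
$$\phi(x\cdot z)+\phi(x'\cdot z)+\nu_1q+\nu_2y^2=\Phi(q,y),$$
where
$$\Phi(q,y)=-\log\big((1+y)^2-q\big)+2y-\lambda_1q-\lambda_2y^2.$$

**Lemma 4.2 (A2).** *For each $\eta\in[0,1/8)$ there are $\beta_1,\beta_2\in[0,0.2]$, with $\beta_1^2\le\eta$, such that:*

1. *$\Phi(q,y)\ge0$ for every $z\notin C$.*
2. *$2\eta-3\eta^2-J(\eta)\ge\eta/125$.*

We begin with some remarks that apply to all our choices of parameters.

If $y\le0$, then $\Phi\ge0$, because $\phi$ is increasing and $\phi(t)+\phi(-t)\ge0$. So we may assume $0<y\le\sqrt\eta$.

We will always have $\nu_2\ge0.31$. Hence, for $0\le y\le\sqrt{1/8}$,
$$\Phi(0,y)\ge y^2(\nu_2-2y/3)\ge0.\tag{8}$$
When $\lambda_1(1+y)^2\le1$, the function $\Phi$ is increasing in $q\geq0$. Therefore
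$$(1-\beta_1)(1+y)\le1\quad\Longrightarrow\quad\Phi(q,y)\ge0.\tag{9}$$
Finally, in the coordinates $y$ and $\zeta=(1+y)^2-q$ we have
$$\Phi=(\lambda_1\zeta-\log\zeta)+2y-\lambda_1(1+y)^2-\lambda_2y^2.\tag{10}$$

**Case 1: $\eta\le0.04$.** Put $e=\sqrt\eta\le0.2$, and take $\beta_1=0.6e$ and $\beta_2=0.18$. By (10),
$$\Phi\ge g(y):=1+\log\lambda_1+2y-\lambda_1(1+y)^2-\lambda_2y^2.$$
Let $y_1=\beta_1/(1-\beta_1)\le e$. Equation (9) covers $y\le y_1$, and $g(y_1)=\Phi(0,y_1)\ge0$.

Using $2\log(1-\beta_1)\ge-2\beta_1-\beta_1^2-\beta_1^3$, we find
$$g(e)\ge e^2(0.0076+0.264e-0.36e^2)\ge0.$$
Since $g$ is concave, $g\ge0$ on $[y_1,e]$. This proves Statement 1.

For Statement 2, we compute $J(\eta)\le\eta(1.44+2.4e-1.44e^2)$. Therefore
$$2\eta-3\eta^2-J(\eta)\ge\eta(0.56-2.4e-1.56e^2)\ge0.0176\,\eta.$$

**Case 2: $\eta\ge0.04$.** We choose a row of the following table with $\eta\in[b_-,b]$. The last four columns are explained below, and their entries are rounded.

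| $[b_-,b]$ | $\beta_1$ | $\beta_2$ | $y_*$ | $H(y_*)$ | $H'(y_*)$ | $U(b_-),\ U(b)$ |
|---|---|---|---|---|---|---|
| $[0.04,0.05]$ | 0.12 | 0.17 | 0.207 | 0.000891 | 0.024 | 0.00402, 0.01126 |
| $[0.05,0.07]$ | 0.13 | 0.19 | 0.238 | 0.000579 | −0.019 | 0.00102, 0.01238 |
| $[0.07,0.09]$ | 0.14 | 0.20 | 0.265 | 0.000504 | −0.010 | 0.00247, 0.01121 |
| $[0.09,0.11]$ | 0.16 | 0.18 | 0.295 | 0.000783 | 0.033 | 0.00139, 0.00922 |
| $[0.11,0.125]$ | 0.16 | 0.20 | 0.307 | 0.001013 | 0.010 | 0.00120, 0.00518 |

Here $U(\eta)=2\eta-3\eta^2-J(\eta)$. This is a concave quadratic, because $2(\nu_1+\nu_2)<3$. It exceeds $0.001$ at both ends of each interval, which proves Statement 2.

Each row has $(1-\beta_1)(1+b)<1$, so (9) covers $y\le b$. Suppose $y\ge b$. Bessel's inequality gives $q/(1-\eta)+y^2/\eta\le1$. Since $y^2\ge\eta b$, we get
$$q\le1+y^2-\eta-\frac{y^2}{\eta}\le1+y^2-b-\frac{y^2}{b}=:q_b(y).$$
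So it suffices to prove that $\Phi\ge0$ on the compact region
$$0\le y\le\sqrt b,\qquad 0\le q\le q_b(y).$$

By (10), $\Phi$ is strictly concave in $y$ when $\zeta$ is fixed. Hence its minimum lies on the boundary of the region. We have already treated the edges $y=0$ and $q=0$. On the remaining edge, $\zeta=(y+b)^2/b$, and $\Phi$ equals
$$H(y)=\log\frac b{(y+b)^2}+2y-\lambda_1(1-b)+Ay^2,\qquad A=\frac{\lambda_1(1-b)}b-\lambda_2.$$
In every row $A>4$, so $H''>8$. The table then gives
$$\min H\ge H(y_*)-\frac{H'(y_*)^2}{16}\ge0.0005-0.0001>0.$$
This completes the proof of Lemma A2. ♠

### 4.3 Proof of the Cell Theorem

The two points of a pair contribute to each other the amount
$$2\Gamma+2\phi(-1+2\eta)=-2\log(1-\eta)-4\eta^2\ge2\eta-3\eta^2.$$
Let $V$ denote the sum over $x\in C$ in the Cell Theorem. Lemma A1 with (7), and Lemma A2 with (6), show that
$$V+\tfrac12p\ge\begin{cases}10^{-4}-O(\epsilon)&\text{for a single},\\ \eta/125-O(\epsilon)&\text{for a pair}.\end{cases}$$

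We need to keep some of the penalty in reserve. In (4) and (6), replace each parameter $\beta$ by the parameter $\beta'$ satisfying $(1-4\theta)\nu'=\nu$, and multiply the inequality by $1-4\theta$. Every $\nu$ we use is at most $0.4$, so $\beta'=(1+O(\theta))\beta$ for small $\theta$.

This gives (7) and (6) with $\frac12-2\theta$ in place of $\frac12$. The extra error is $O(\theta)$ in (7). In (6) it is $O(\theta\eta)$, because $\beta_1^2\le\eta$.

So, for a sufficiently small absolute $\theta$, the quantity $V+(\frac12-2\theta)p$ is at least $10^{-5}-O(\epsilon)$ for a single, and at least $\eta/250-O(\epsilon)$ for a pair. We add $\theta p$ to both sides and apply Lemma 2.1. ♠

## 5 The Interaction Theorem

### 5.1 Two Lemmas

Index all the pairs, good or bad, by $i$. Given two pairs $i\ne j$, put
$$K=u_i\cdot u_j,\qquad M=u_i\cdot w_j,\qquad M'=w_i\cdot u_j,\qquad S=w_i\cdot w_j,$$
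$$\tau_{ij}=K^2+M^2+M'^2+S^2.$$
The four inner products between the two pairs are
$$S+\sigma\sigma'K+\sigma M+\sigma'M',\qquad\sigma,\sigma'=\pm1.$$
Let $\Omega_{ij}$ be the sum of $\omega$ over these four numbers. From the definition of $r$, we have
$$\sum_{j\ne i}\tau_{ij}\le r_i/2.\tag{11}$$
In particular, $\tau_{ij}\le\delta/2$ if either pair is good.

**Lemma 5.1 (B1).** *If either pair is good, then $\Omega_{ij}=O(|S|\tau_{ij}+|KMM'|)$.*

**Proof:** All arguments of $\omega$ below have absolute value at most $2\sqrt{\tau_{ij}}\le1/2$. On $[-1/2,1/2]$ we have $\omega'(t)=O(t^2)$ and $\omega'''=O(1)$.

Replacing $S$ by $0$ therefore changes $\Omega_{ij}$ by $O(|S|\tau_{ij})$. Since $\omega$ is odd, what remains is
$$\frac12\sum_{\sigma_1,\sigma_2,\sigma_3=\pm1}\sigma_1\sigma_2\sigma_3\ \omega(\sigma_1K+\sigma_2M+\sigma_3M').$$
This is a mixed third difference, so it is $O(|KMM'|)$. ♠

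**Lemma 5.2 (B2).** $\sum_{i,j}(u_i\cdot w_j)^2=O(D+W+\Delta)$.

**Proof:** Let $Y=\sum_jw_jw_j^T$ and $T=\operatorname{tr}(FY)$. Note that $\operatorname{tr}Y\le D+W$.

The matrix $F-2\sum_iu_iu_i^T-2Y$ is positive semidefinite. Hence both $\operatorname{tr}Y^2$ and the sum in the lemma are at most $T/2$. By the Cauchy–Schwarz inequality,
$$T\le\alpha\operatorname{tr}Y+\sqrt{\Delta T/2}\le\alpha\operatorname{tr}Y+T/2+\Delta/4.$$
Therefore $T\le6(D+W)+\Delta/2$. ♠

### 5.2 Proof of the Interaction Theorem

Suppose first that $x$ is a single and $z$ lies in a good pair. Then $(x\cdot z)^2\le2\delta$, so $\omega(x\cdot z)=O(\sqrt\delta)(x\cdot z)^2$. These terms sum to $O(\sqrt\delta)D$.

All remaining terms belong to blocks $\Omega_{ij}$, and we apply Lemma B1. Since $|K|\le\sqrt\delta$, we have $|KMM'|\le\sqrt\delta(M^2+M'^2)$. By Lemma B2, these terms sum to $O(\sqrt\delta)(D+W+\Delta)$.

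It remains to sum the terms $|S|\tau_{ij}$. If both pairs are good, we use $|S|\le(\eta_i+\eta_j)/2$. By (11), the total is $O(\delta)W$.

If $i$ is bad and $j$ is good, we use $|S|\le\sqrt{\delta\eta_i}$. By (11), the sum over $j$ is at most $\sqrt{\delta\eta_i}\,r_i/2$. Now $\sqrt\eta\,r\le2d$ for every pair. Indeed, for $r\le1$ we have $\sqrt\eta\,r\le(\eta+r^2)/2\le d$, and for $r\geq1$ we have $r\le2r^2/(1+r)$. So these terms sum to $O(\sqrt\delta)D$. ♠

## 6 Local Analysis

This section places no restriction on $L/n$. Let $f=f_s$ with $s>-2$. All derivatives of $f$ are positive on $[-1,1)$.

**Theorem 6.1 (Local).** *A doubled frame is a nondegenerate local minimizer of $E_s$ provided that*
$$f'(-1)-f'(0)+f''(0)>\alpha\,a\,f'''(a).\tag{12}$$

**Proof:** The involution $(x_i,x_i')\mapsto(-x_i',-x_i)$ preserves the energy and fixes the doubled frame. Its $+1$ eigenspace consists of the variations that keep each pair antipodal. Its $-1$ eigenspace consists of the *bending* variations. By symmetry, the gradient vanishes on the bending variations, and the Hessian has no cross terms between the two eigenspaces.

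**Antipodal variations.** Write the even part of $f$ as $g(t^2)$, so that $g',g''>0$. On antipodal configurations, the energy equals a constant plus
$$g'(a^2)\Delta+4\sum_{i\neq j}\Big(g(K_{ij}^2)-g(a^2)-g'(a^2)(K_{ij}^2-a^2)\Big),\qquad K_{ij}=u_i\cdot u_j.$$
Every term is nonnegative and vanishes at the frame. So the gradient vanishes and the Hessian is positive semidefinite.

Since $g''>0$ and $a\ne0$, a null direction of the Hessian must fix every $K_{ij}$ to first order. The vectors $u_i$ span $\mathbb R^n$, so such a direction is an infinitesimal rotation.

**Bending variations.** Replace $\pm u_i$ by $\pm\sqrt{1-\|w_i\|^2}\,u_i+w_i$, where $w_i\perp u_i$. Put $W=\sum\|w_i\|^2$ and $\ell=L/n$. Let $Q$ be the second-order term of $E_s/2$.

The antipodal pairs contribute $2f'(-1)W$ to $Q$. In the notation of §5.1, a block $i<j$ contributes at least
$$2\big(f'(a)+f'(-a)\big)S-a\big(f'(a)-f'(-a)\big)\big(\|w_i\|^2+\|w_j\|^2\big)+2f''(-a)(M^2+M'^2).$$
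We sum over $i<j$, using
$$\sum S\ge-W/2,\qquad\sum(M^2+M'^2)=\ell W,\qquad a^2(L-1)=\ell-1.$$
The result is
$$\frac QW\ge2f'(-1)-f'(a)-f'(-a)-(\ell-1)\frac{f'(a)-f'(-a)}a+2\ell f''(-a).$$
With $B=f'''(a)$, Taylor's theorem gives
$$f'(a)+f'(-a)\le2f'(0)+a^2B,\qquad\frac{f'(a)-f'(-a)}a\le2f''(0)+2aB,$$
$$f''(-a)\ge f''(0)-aB.$$
Hence $Q/W\ge2\big(f'(-1)-f'(0)+f''(0)\big)-4\ell aB$. This is positive by (12). ♠

**Corollary 6.2.** *Suppose $\alpha\le3$. For fixed $s>-2$, doubled frames are nondegenerate local minimizers of $E_s$ when $n$ is large. For large $n$, the same holds simultaneously for all $s\in[0,2n^{2/5}]$.*

**Proof:** We have $a\le n^{-1/2}$. The left side of (12) equals $\int_{-1}^0(1+t)f'''(t)\,dt>0$, which gives the first statement.

For $s=2\sigma\ge0$, the left side is $2^{-1-\sigma}+\sigma\ge(1+\sigma)/2$. So (12) follows from $6a(2+\sigma)(1-a)^{-3-\sigma}<1$. This holds for all $\sigma\le n^{2/5}$ once $n$ is large. ♠

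## 7 The Counting Theorem

We use the Steiner frames of [GS] and [FMT]. The idea of getting many examples from independent choices at the points of a design is familiar from the prolific constructions of strongly regular graphs; see [F].

### 7.1 The Construction

A *Steiner system* $S(2,k,v)$ is a family of $k$-element blocks in a $v$-element set such that any two points lie in exactly one block. Wilson's theorem [Wi] says that, for fixed $k$, such a system exists for all large $v$ satisfying $(k-1)\mid(v-1)$ and $k(k-1)\mid v(v-1)$.

Fix an odd $k$ with $k/(k-1)<1+\epsilon$. Let $m$ be a large multiple of the order of $2$ modulo $k$. In this section, put
$$r=2^m-1,\qquad v=r(k-1)+1.$$
Since $k\mid r$, Wilson's theorem applies. The resulting system has $n_0=vr/k$ blocks, and $r$ blocks pass through each point.

For each point $P$, choose a bijection $\pi_P$ from the blocks through $P$ to $\mathbb F_2^m-\{0\}$. Define
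$$u_{P,h}=r^{-1/2}\sum_{B\ni P}(-1)^{\pi_P(B)\cdot h}e_B\in\mathbb R^{n_0},\qquad h\in\mathbb F_2^m.$$
These are $L=v(r+1)$ unit vectors. Any two have inner product $\pm1/r$, and $\sum uu^T=(L/n_0)I$.

Let $G_\pi$ be their Gram matrix, and put $n=L-n_0$. The matrix
$$\frac Ln\Big(I-\frac{n_0}LG_\pi\Big)$$
is a multiple of a projection of rank $n$. It has unit diagonal, and its off-diagonal entries are those of $G_\pi$ multiplied by $-n_0/n$. Hence it is the Gram matrix of an ETF $\{\tilde u_{P,h}\}$ in $\mathbb R^n$.

Let $X_\pi$ be the corresponding doubled frame. As $m\to\infty$, we have $L/n\to k/(k-1)$.

### 7.2 Proof of Theorem 1.2

There are $(r!)^v$ choices of $\pi=(\pi_P)$. Mark the $v(m+1)$ vectors $\tilde u_{P,h}$ for which $h$ is zero or a standard basis vector.

If $B$ is the block through $P$ and $P'$, then the sign of $-\tilde u_{P,h}\cdot\tilde u_{P',0}$ is $(-1)^{\pi_P(B)\cdot h}$. So the inner products of the marked vectors determine $\pi$.

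A congruence from $X_\pi$ to a fixed configuration sends the marked vectors to one of at most $N^{v(m+1)}$ lists. Therefore the number of congruence classes is at least
$$\frac{(r!)^v}{N^{v(m+1)}}=\exp\big((1-o(1))\,vr\log r\big)=N^{(1/4-o(1))N}.$$
Here we used $vr\sim N/2$ and $\log r\sim\frac12\log N$. Theorem 1.1 and Corollary 6.2 finish the proof. ♠

## 8 The Phase Transition Theorem

### 8.1 A Competitor

**Lemma 8.1.** *Under the hypotheses of Theorem 1.3, doubled frames do not minimize $E_s$ at $s=2n^{2/5}$.*

**Proof:** Put $\sigma=n^{2/5}$, and use the potential $\sigma f_s(t)=(1-t)^{-\sigma}-1$. The energy per point of a doubled frame is at least
$$\tfrac12(N-2)\sigma^2a^2-1\ge\epsilon'\sigma^2-1.$$

For each prime power $q$, there are $(q+1)(q^3+1)$ unit vectors in dimension $q^3-q^2+q$ whose mutual inner products are at most $q^{-2}$. See [CGS], or Table 1 of [CK].

Take $q$ to be a power of $2$ with $q^3\le n<8q^3$. For large $n$, we can select $N$ of these vectors and regard them as points of $S^{n-1}$. Their energy per point is at most
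$$N\big((1-q^{-2})^{-\sigma}-1\big)\le2N\sigma q^{-2}\le24\sigma n^{1/3}.$$
Since $2/5>1/3$, this is smaller than $\epsilon'\sigma^2-1$ for large $n$. ♠

### 8.2 Proof of Theorem 1.3

Statement 3 follows from Corollary 6.2 and Lemma 8.1.

For given $(n,L)$, there are finitely many doubled frames up to congruence, and they all have the same energy for every $s$. Let $\mathcal S$ be the set of $s\in[0,2n^{2/5}]$ for which they are the only minimizers. Theorem 1.1 says that $0\in\mathcal S$.

We claim that $\mathcal S$ is relatively open. Suppose $s_j\to s\in\mathcal S$. Since $f_{s_j}\ge f_0$, the minimizers of $E_{s_j}$ stay away from collisions. So every limit of such minimizers minimizes $E_s$, and hence is a doubled frame.

That doubled frame is a critical point for every exponent, and it is nondegenerate at $s$. By the implicit function theorem, its rotations are the only nearby critical points for nearby exponents. Hence $s_j\in\mathcal S$ for large $j$. This proves the claim.

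Let $s_*$ be the smallest point of $[0,2n^{2/5}]-\mathcal S$. It exists by Lemma 8.1 and the claim, and it is positive. Statement 1 holds by construction.

By continuity, the doubled frames still minimize $E_{s_*}$. So $s_*<2n^{2/5}$, by Lemma 8.1. Since $s_*\notin\mathcal S$, some other configuration is also a minimizer. This is Statement 2. ♠
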